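\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\eps}{\varepsilon}

\title{Sharp Gaussian couplings for suprema of empirical processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

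\begin{abstract}
We study how closely the supremum of an empirical process can be coupled with the supremum of the corresponding Gaussian process. For $N$ functions bounded by $b$, the mean error is at most $Cb\,n^{-1/2}\log(eN)$, with no condition on variances or correlations. For VC type classes it is $O(n^{-1/2}\log n)$ when the envelope is bounded, and $O(n^{-1/2+1/q})$ when the envelope has $q$ moments. These rates replace the $n^{-1/6}$ rate of Chernozhukov, Chetverikov and Kato. For finite and for VC type classes we determine the worst-case error up to universal constants, for every sample size and every distribution of the envelope. As a by-product, the central limit theorem over rectangles in $\R^p$ holds for bounded standardized i.i.d.\ vectors with arbitrary correlations as soon as $\log^3p=o(n)$. The proof runs Lindeberg's method along a path perturbed by logarithms of likelihood ratio martingales.
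\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be i.i.d.\ with law $P$ on a measurable space $(S,\mathcal S)$, and let $\mF$ be a class of measurable functions with envelope $F$. Both $P$ and $\mF$ may change with $n$. Write
\[
\bG_nf=\frac1{\sqrt n}\sum_{i=1}^n(f(X_i)-Pf),\qquad Z=\sup_{f\in\mF}\bG_nf,
\]
and let $G_P$ be the centered Gaussian process with the covariance of $\bG_n$. We ask how small $|Z-\tZ|$ can be made when $\tZ$ has the law of $\sup_{f\in\mF}G_Pf$. Such couplings justify Gaussian critical values for confidence bands and tests, even when $Z$ has no limit law.

One approach is to couple the entire processes. For half-lines, Koml\'os, Major and Tusn\'ady \cite{KMT} achieved the rate $n^{-1/2}\log n$, and Rio \cite{R94} extended their construction to classes of bounded variation on $[0,1]^d$. This approach must deteriorate with the dimension: for Euclidean balls it cannot beat $n^{-1/(2d)}$ \cite{B85}. Chernozhukov, Chetverikov and Kato \cite{CCK14} coupled the suprema directly. They obtained the rate $n^{-1/6}$, up to logarithms, for every bounded VC type class; see also \cite{CCK16}.

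Most later progress concerns the Kolmogorov distance over rectangles, for normalized sums of vectors in $\R^p$ whose coordinates have unit variance. We list the rates up to logarithms. The rate $n^{-1/4}$ was proved in \cite{CCKK22}, and $n^{-1/2}$ under nondegeneracy conditions in \cite{CCK23,FKLZ,AL}, among others. For a general covariance $\Sigma$, Gao and Zhang \cite{GZ} recently reached $n^{-1/3}$. Lopes and Masini \cite{LM} and Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK26} then reached $n^{-1/2}$. For coordinates bounded by $b$, the sharpest of these bounds \cite{CCKK26} is of order
\begin{equation}\label{eq:known}
\frac{b\,g_\Sigma L}{\sqrt n}\sqrt{\min\Big\{L,\ 1+\log_+\frac{\sqrt n}{b\sqrt L}\Big\}},
\end{equation}
where $L=\log(ep)$ and $g_\Sigma$ is the expected sup-norm of an $N(0,\Sigma)$ vector. It is conjectured there that the last factor is unnecessary. Integrating (\ref{eq:known}) gives couplings of suprema, but with extra logarithmic factors and with constants that blow up as the smallest variance tends to zero.

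We prove that the maximum of $N$ functions bounded by $b$ admits a coupling with
\[
\bE|Z-\tZ|\le Cb\,n^{-1/2}\log(eN),
\]
under no further assumption. From this we derive an abstract approximation theorem (Theorem \ref{main}) and a theorem for VC type classes (Theorem \ref{vc}). In particular, the supremum over \emph{every} bounded VC type class can be coupled at the Koml\'os--Major--Tusn\'ady rate. Theorem \ref{lower} gives matching lower bounds. Our upper bounds concern the mean error. We prove neither exponential tails nor the full conjecture of \cite{CCKK26}, although for i.i.d.\ vectors we do obtain the condition for convergence that the conjecture predicts.

The proof uses Lindeberg's method with a smooth maximum, as in \cite{C05}. By Pr\'ekopa's theorem \cite{P73}, the probability that a given coordinate attains the smoothed maximum is log-concave in the location. This bounds each Taylor remainder by a Fisher information. (Derivative bounds free of the rank of $\Sigma$ are also central to \cite{GZ,CCKK26}, and \cite{LM} also invokes Pr\'ekopa's theorem.) Bounding these informations one at a time would give $\log N\cdot\log n$. The main new step is to perturb the partial sums so that each step gains a multiple of its own Fisher information, while the total gain cannot exceed a multiple of $\log N$. This is a non-Gaussian substitute for the identity between entropy and the energy of F\"ollmer's drift \cite{L13}. An additive $\log n$ remains. We remove it by combining the optimal design argument of \cite{KW} with the matching of three moments by a law with a Gaussian component, a device used in \cite{Z20,GZ,AL}.

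\subsection{Organization}
Section \ref{sec:main} states the results and Section \ref{sec:app} applies them. Section \ref{sec:max} proves the inequality for maxima on which they rest. Section \ref{sec:emp} collects tools for empirical processes, and Section \ref{sec:proofs} completes the proofs.

\subsection{Notation}
The letters $c,C$ and the symbol $\lesssim$ refer to positive universal constants. We write $|x|$, $|x|_1$ and $|x|_\infty$ for the usual norms, and $m(x)=\max_jx_j$. The norm of $L^q(Q)$ is $\|\cdot\|_{Q,q}$, and $e_Q$ is the $L^2(Q)$ semimetric. The covering number $N(\mF,e_Q,\eps)$ counts open balls centered in $\mF$. For a process $G$ we put $\|G\|_\mF=\sup_{f\in\mF}|Gf|$.

For integrable real random variables, $\W(\xi,\xi')$ is the supremum of $|\bE\varphi(\xi)-\bE\varphi(\xi')|$ over $1$-Lipschitz functions $\varphi$. The quantile coupling has mean error exactly $\W$. We assume that the probability space carries a uniform variable independent of the sample, so that this coupling can be built with the given $Z$.

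\section{Approximation theorems}\label{sec:main}

We work under the following conditions, which are those of \cite{CCK14} with only two moments.
\begin{enumerate}
\item[(A1)] $\mF$ is pointwise measurable: each member is the pointwise limit of a sequence from a fixed countable subclass.
\item[(A2)] The envelope $F$ is measurable and $0<\|F\|_{P,2}<\infty$.
\item[(A3)] $G_P$ has a tight version in $\ell^\infty(\mF)$, which is the version we use.
\end{enumerate}
For $\eps>0$, let $\mF_\eps=\{f-g:f,g\in\mF,\ e_P(f,g)<\eps\|F\|_{P,2}\}$ and
\[
\phi_n(\eps)=\bE\|\bG_n\|_{\mF_\eps}\vee\bE\|G_P\|_{\mF_\eps},\qquad
H(\eps)=1+\log N(\mF,e_P,\eps\|F\|_{P,2}).
\]
The envelope enters through its decreasing rearrangement $F^*(u)=\inf\{t\ge0:P(F>t)\le u\}$, which vanishes for $u\ge1$. Define
\[
\Delta_n(H)=\Big(H\int_0^{H/n}F^*(u)^2\,du\Big)^{1/2}.
\]
H\"older's inequality gives
\begin{equation}\label{eq:holder}
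\Delta_n(H)\le\|F\|_{P,q}\,H^{1-1/q}\,n^{-1/2+1/q},\qquad 2\le q\le\infty.
\end{equation}

\begin{theorem}[\textbf{Coupling for general classes}]\label{main}
Under (A1)--(A3), there is $\tZ\stackrel d=\sup_{f\in\mF}G_Pf$ such that, for all $\eps>0$,
\[
\bE|Z-\tZ|\le2\phi_n(\eps)+C\Delta_n(H(\eps)).
\]
\end{theorem}

We call $\mF$ \emph{VC type} with constants $A\ge e$ and $v\ge1$ if $N(\mF,e_Q,\eps\|F\|_{Q,2})\le(A/\eps)^v$ for all $0<\eps\le1$ and all finitely supported probability measures $Q$ with $QF^2>0$. For such a class put $V=v\log A$ and
\[
\Delta_n^{\rm VC}=\Delta_n(V)+\frac v{\sqrt n}\int_{V/n}^\infty F^*(u)\,\frac{du}u .
\]
For VC type classes, (A3) follows from (A2) by Dudley's criterion.

\begin{theorem}[\textbf{Coupling for VC type classes}]\label{vc}
Let $\mF$ be VC type and satisfy (A1) and (A2). Then there is $\tZ\stackrel d=\sup_{f\in\mF}G_Pf$ with $\bE|Z-\tZ|\le C\Delta_n^{\rm VC}$. In particular,
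\begin{equation}\label{eq:vc}
\bE|Z-\tZ|\le
\begin{cases}
C\|F\|_{P,\infty}\,n^{-1/2}\{V+v\log_+(n/V)\},\\[2pt]
Cq\,\|F\|_{P,q}\,V^{1-1/q}\,n^{-1/2+1/q},&2\le q<\infty.
\end{cases}
\end{equation}
\end{theorem}

Neither $\Delta_n$ nor $\Delta_n^{\rm VC}$ can be reduced by more than a constant factor.

\begin{theorem}[\textbf{Matching lower bounds}]\label{lower}
Fix $n\ge1$ and a law on $[0,\infty)$ with finite positive second moment. In each case below there are a probability space and a finite class $\mF$, with an envelope of this law, such that the inequality holds for every coupling of $Z$ and $\tZ$.
\begin{enumerate}
\item[(i)] Given $N\ge1$, the class has $N$ members and $\bP\{|Z-\tZ|\ge c\Delta_n(\log(eN))\}\ge c$.
\item[(ii)] Given $A\ge6$ and $v\ge2$, the class is VC type with these constants and $\bP\{|Z-\tZ|\ge c\Delta_n^{\rm VC}\}\ge c$.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with the earlier coupling]
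Theorem 2.1 of \cite{CCK14} needs three moments. Besides $\phi_n(\eps)$, its bound contains terms proportional to $n^{-1/4}H^{1/2}$ and $n^{-1/6}H^{2/3}$, where $H\asymp H(\eps)\vee\log n$. Its specialization to VC type classes \cite[Corollary 2.2]{CCK14} assumes $q\ge4$, $\|F\|_{P,q}\le b$ and $P|f|^k\le\sigma^2b^{k-2}$ for $k=2,3,4$. It gives an error of order
\[
\frac{bK_n}{n^{1/2-1/q}}+\frac{(b\sigma)^{1/2}K_n^{3/4}}{n^{1/4}}+\frac{(b\sigma^2K_n^2)^{1/3}}{n^{1/6}},\qquad K_n=v\log(n\vee Ab/\sigma),
\]
in probability. Inequality (\ref{eq:vc}) deletes the last two terms. For $q<\infty$ it also deletes the factor $\log n$ from the first.
\end{remark}

\begin{remark}[Scope of the optimality]
The results identify the worst-case rate, both in mean and in probability. An individual class may do better. Markov's inequality turns our bounds into bounds holding with probability $1-\gamma$, at the price of a factor $1/\gamma$. We do not claim that this dependence is optimal, and for very small $\gamma$ the bounds of \cite{CCK14,CCK16} may be preferable.
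\end{remark}

\section{Applications}\label{sec:app}

In the first two examples, $\mG$ is a fixed VC type class of functions of a response $Y$, with envelope $G$. The class $\mF_n$ is assumed pointwise measurable, $Z_n$ is the supremum of its empirical process, and $\tZ_n$ is the coupled Gaussian supremum.

\subsection{Local empirical processes}
Let $k$ be a bounded kernel on $\R^d$ whose translates and dilates form a VC type class with constant envelope. For a bandwidth $h_n$ and uniformly bounded weights $c_n(x,g)$, let $\mF_n$ consist of the functions
\[
(y,t)\mapsto c_n(x,g)\,h_n^{-d/2}g(y)\,k((t-x)/h_n),
\]
where $g\in\mG$ and $x$ ranges over a subset of $\R^d$. Products of VC type classes are VC type \cite[Corollary A.1]{CCK14}. Hence $\mF_n$ is VC type with constants independent of $n$ and envelope proportional to $h_n^{-d/2}G$, and (\ref{eq:vc}) gives the following.

\begin{proposition}[Kernel statistics]
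If $G$ is bounded, then $\bE|Z_n-\tZ_n|=O((nh_n^d)^{-1/2}\log n)$. If $\bE G^q(Y)<\infty$ with $2\le q<\infty$, then $\bE|Z_n-\tZ_n|=O((n^{1-2/q}h_n^d)^{-1/2})$.
\end{proposition}

The rates in \cite[Propositions 3.1 and 3.2]{CCK14} contain the term $(nh_n^d)^{-1/6}\log n$. The rate obtained from \cite{R94} for density estimation contains $(nh_n^d)^{-1/(2d)}\sqrt{\log n}$.

\subsection{Series empirical processes}
Let $b_n(t)$ be a vector of basis functions on $[0,1]^d$, and let $\xi_n=\sup_t|b_n(t)|$. Let $\mF_n$ consist of the functions $(y,t)\mapsto g(y)\,\alpha_n(x,g)^Tb_n(t)$ with $x\in[0,1]^d$ and $g\in\mG$. Suppose that $|\alpha_n|$ is uniformly bounded. Suppose also that $\alpha_n$ is Lipschitz, for the Euclidean distance in $x$ and the $L^2$ distance in $g$, with constant at most polynomial in $n$. The proof of \cite[Proposition 3.3]{CCK14} shows that $\mF_n$ is VC type with $v=O(1)$, $\log A=O(\log n)$ and envelope proportional to $\xi_nG$. So (\ref{eq:vc}) applies again.

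\begin{proposition}[Series statistics]
If $G(Y)\in L^q$ with $2\le q\le\infty$, then $\bE|Z_n-\tZ_n|=O(\xi_nn^{-1/2+1/q}\log^{1-1/q}n)$.
\end{proposition}

The rate in \cite{CCK14} contains the term $\xi_n^{1/3}n^{-1/6}\log n$.

\subsection{Rectangles in high dimensions}

\begin{proposition}[Convergence in Kolmogorov distance]\label{rect}
Let $X_i$ be i.i.d.\ centered vectors in $\R^p$ whose covariance $\Sigma$ has unit diagonal, and let $Y\sim N(0,\Sigma)$. Suppose that $|X_1|_\infty$ has $L^q$ norm at most $b$, where $2\le q\le\infty$. Then for every rectangle $R$,
\[
\Big|\bP\Big(n^{-1/2}\sum_{i=1}^nX_i\in R\Big)-\bP(Y\in R)\Big|\le C\sqrt{r_n},\qquad
r_n=\frac{b\,g_\Sigma\log^{1-1/q}(ep)}{n^{1/2-1/q}}.
\]
\end{proposition}

The quantity $r_n$ is the order of the lower bounds in \cite{CCKK26}, whose upper bounds under this moment condition carry an additional logarithmic factor. Our bound is weaker than theirs when $r_n$ is very small, but it shows that $r_n\to0$ suffices for convergence. For uniformly bounded coordinates it is therefore enough that $\log^3p=o(n)$. By Cram\'er's moderate deviation theorem, this is already the threshold for independent skewed coordinates.

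\section{A sharp coupling inequality for maxima}\label{sec:max}

For integrable random vectors in $\R^p$, define
\[
d(U,U')=\sup_{a\in\R^p}\W\big(m(a+U),\,m(a+U')\big).
\]
This is a positively homogeneous semimetric on laws. It is at most $\bE|U-U'|_\infty$ under any coupling, and it does not increase when an independent vector is added to both arguments.

In this section $L=\log(ep)$. Except in Corollary \ref{finite}, $X,X_1,X_2,\dots$ are i.i.d.\ centered vectors in $\R^p$ with covariance $\Sigma$ and $|X|_\infty\le\delta$. We write $S_n=\sum_{i\le n}X_i$, $Y\sim N(0,\Sigma)$ and $T_n\sim N(0,n\Sigma)$. Auxiliary variables are independent unless stated otherwise.

\begin{theorem}[Maxima of bounded sums]\label{max}
For all $n,p\ge1$, we have $d(S_n,T_n)\le C\delta L$.
\end{theorem}

\begin{corollary}[Finite classes]\label{finite}
If $f_1,\dots,f_N$ have an envelope $F\in L^2(P)$, then
\[
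d\big((\bG_nf_j)_j,(G_Pf_j)_j\big)\le C\Delta_n(\log(eN)).
\]
\end{corollary}

\begin{proof}
Let $H=\log(eN)$ and $\tau=F^*(H/n)$. Since $P(F>\tau)\le H/n$ and $F^*$ is non-increasing,
\begin{equation}\label{eq:trunc}
\sqrt H\,\|F1\{F>\tau\}\|_{P,2}\le\Delta_n(H),\qquad \tau H/\sqrt n\le\Delta_n(H).
\end{equation}
Let $f_j'=f_j1\{F>\tau\}$. By symmetrization and the sub-Gaussian maximal inequality, $\bE\max_j|\bG_nf_j'|$ and $\bE\max_j|G_Pf_j'|$ are at most $C\sqrt H\|F1\{F>\tau\}\|_{P,2}$. Apply Theorem \ref{max} to the centered versions of $f_j-f_j'$, with $\delta=2\tau/\sqrt n$.
\end{proof}

\subsection{Log-concave families}

Let $\rho_z(x)>0$ be a probability density in $z$, with respect to a measure $\mu$, for each $x\in\R^p$. We call the family \emph{admissible} if each $x\mapsto\log\rho_z(x)$ is concave and differentiable with $|\nabla\log\rho_z|_1\le3$. For fixed $x$, write $\langle h\rangle=\int h_z\rho_z(x)\mu(dz)$ and
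\[
\ell_z(y)=y^T\nabla\log\rho_z(x),\qquad R_z(y)=\frac{\rho_z(x+y)}{\rho_z(x)}-1-\ell_z(y).
\]
The total mass is constant in $x$, so $\langle\ell(y)\rangle=\langle R(y)\rangle=0$.

\begin{lemma}[Remainders and Fisher information]\label{rem}
For an admissible family the following hold.
\begin{enumerate}
\item[(i)] If $|y|_\infty\le1$, then $\langle|R(y)|\rangle\lesssim\langle\ell(y)^2\rangle$.
\item[(ii)] If $\delta\le1$, $0\le s\le1$ and $j=j(z)$ is a measurable index, then $\bE\langle|Y_j|\,|R(sY)|\rangle\lesssim\delta\,\bE\langle\ell(Y)^2\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_z(x+y)/\rho_z(x)=e^{\ell_z(y)}(1-\beta_z(y))$. By log-concavity, $0\le\beta_z\le1$, $\beta_z(0)=0$, and $\beta_z$ has convex sublevel sets. Put $\kappa=\ell^2e^{|\ell|}$. We have
\[
R=(e^\ell-1-\ell)-e^\ell\beta,\qquad 0\le e^\ell-1-\ell\le\kappa.
\]
Since $\langle R\rangle=0$, it follows that $\langle e^\ell\beta\rangle\le\langle\kappa\rangle$ and $\langle|R|\rangle\le2\langle\kappa\rangle$. This proves (i).

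Treating $|\ell|\le1$ and $|\ell|>1$ separately gives $\beta\le3e^\ell\beta+\kappa$ and $e^\ell\beta\le3\beta+\kappa$. Both $\beta$ and $\kappa$ are non-decreasing along rays from the origin. Hence, for all $y$,
\begin{equation}\label{eq:beta}
\langle\beta(y)\rangle\le4\langle\kappa(y)\rangle,\qquad |R_z(sy)|\le2\kappa_z(y)+3\beta_z(y).
\end{equation}
The variable $\ell_z(Y)$ is centered normal with variance at most $9$. Therefore
\[
\bE|Y_j|\kappa_z(Y)\lesssim\delta\,\bE\ell_z(Y)^2,\qquad \bE\kappa_z(2Y)\lesssim\bE\ell_z(Y)^2.
\]
By (\ref{eq:beta}), it remains to show that $\bE|Y_j|\beta_z(Y)\lesssim\delta\,\bE\beta_z(2Y)$.

Write $Y=\xi w+Y'$, where $w$ is a fixed vector, $\xi$ is standard normal and independent of $Y'$, and $Y_j=\Sigma_{jj}^{1/2}\xi$. Since $|t|e^{-t^2/2}\lesssim e^{-t^2/8}$, we have $\bE|\xi|\beta_z(Y)\lesssim\bE\beta_z(2\xi w+Y')$. Convexity of the sublevel sets gives $\beta_z(y)\le\beta_z(y+y')+\beta_z(y-y')$. Take $y'=\sqrt3\,Y''$, where $Y''$ is an independent copy of $Y'$. Then $\bE\beta_z(2\xi w+Y')\le2\bE\beta_z(2Y)$, as required.
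\end{proof}

We use two families. Let $\psi(x)=\log\sum_je^{x_j}$ and $w_j=\partial_j\psi$. Let $\zeta$ have the logistic density $\lambda(t)=e^{-t}(1+e^{-t})^{-2}$. For $U\sim N(0,k\Sigma)$ with $k>0$, set
\[
\pi_j(x)=\bE w_j(x+U),\qquad \rho_{j,t}(x)=\bE\big[w_j(x+U)\,\lambda(t-\psi(x+U))\big].
\]
These are probability densities on $\{1,\dots,p\}$ and on $\{1,\dots,p\}\times\R$, and $\int\rho_{j,t}\,dt=\pi_j$. The functions
\begin{equation}\label{eq:lc}
w_j(x)=\frac{e^{x_j}}{\sum_le^{x_l}},\qquad w_j(x)\lambda(t-\psi(x))=\frac{e^{x_j-t}}{(1+\sum_le^{x_l-t})^2}
\end{equation}
are log-concave in $(x,t)$, and their logarithms are $3$-Lipschitz in $x$ for $|\cdot|_\infty$. Averaging over $U$ preserves the second property. It preserves the first because marginals of log-concave functions are log-concave \cite{P73}. So both families are admissible.

We write $\langle\cdot\rangle,\ell_j,R_j$ for the first family and $\langle\cdot\rangle^*,\ell_{j,t},R_{j,t}$ for the second. Put
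\[
\mI(x)=\bE\langle\ell_j(X)^2\rangle,\qquad\mI^*(x)=\bE\langle\ell_{j,t}(X)^2\rangle^*.
\]
Neither quantity changes if $X$ is replaced by $Y$.

\begin{lemma}[Information in the value of the maximum]\label{value}
We have $\mI(x)\le\mI^*(x)\le\mI(x)+C/k$.
\end{lemma}

\begin{proof}
Write $U=(k\Sigma)^{1/2}\xi$ with $\xi\sim N(0,I_p)$. Given $\xi$, draw $(J,M)$ from the density $w_j(x+U)\lambda(t-\psi(x+U))$. Gaussian integration by parts gives
\[
(k\Sigma)^{1/2}\nabla\log\pi_j=\bE[\xi\mid J=j],\qquad(k\Sigma)^{1/2}\nabla\log\rho_{j,t}=\bE[\xi\mid J=j,M=t].
\]
Hence $k(\mI^*-\mI)=\bE\big|\bE[\xi\mid J,M]-\bE[\xi\mid J]\big|^2$.

From now on we condition on $J=j$. By (\ref{eq:lc}), $(\xi,M)$ has a positive log-concave density. The density of $\xi$ is a log-concave multiple of the standard normal density, so $\Cov(\xi)\preceq I_p$ by the Brascamp--Lieb inequality \cite{BL}. Center $\xi$, standardize $M$, and let $h$ be the density of $M$. We must bound $\bE|\bE[\xi\mid M]|^2$.

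For a unit vector $\theta$, write $\theta^T\xi=a_1M+a_2M'$, where $(M,M')$ is centered with identity covariance and $a_1^2+a_2^2\le1$. This pair is log-concave. Every centered log-concave density on $\R^2$ with identity covariance is at most $Ce^{-2c(|t|+|t'|)}$ at $(t,t')$; see, for example, \cite{F13}. Thus $h(t)\lesssim e^{-2c|t|}$ and $\bE[e^{c|M'|}\mid M=t]\lesssim1/h(t)$. The latter implies $\bE[|M'|\mid M=t]\lesssim h(t)^{-1/4}$. These bounds are uniform in $\theta$, so
\[
|\bE[\xi\mid M=t]|\le|t|+Ch(t)^{-1/4}.
\]
Squaring and integrating against $h$ gives at most $2+C\int h^{1/2}\lesssim1$.
\end{proof}

\subsection{A perturbed Lindeberg argument}

Fix a $1$-Lipschitz function $\varphi$. With $U$ as above, define
\[
\Psi(x)=\bE\psi(x+U),\qquad\Phi(x)=\bE\varphi(\psi(x+U)+\zeta).
\]
Then $\partial_j\Psi=\pi_j$ and $\partial_j\Phi=\int\varphi'(t)\rho_{j,t}\,dt$.

\begin{lemma}[One perturbed step]\label{step}
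Let $\delta\le1/6$ and $|\alpha|\le1$. Fix $x$ and define $\eta\in\R^p$ by $\eta_j=\log(1+\ell_j(X))$. Then, for a universal constant $C_0\ge1$,
\begin{align}
\big|\bE\Psi(x+X+\alpha\eta)-\bE\Psi(x+Y)-\tfrac\alpha2\mI(x)\big|&\le C_0(\delta+\alpha^2)\,\mI(x),\label{eq:a}\\
\big|\bE\Phi(x+X+\alpha\eta)-\bE\Phi(x+Y)\big|&\le C_0\,\mI^*(x).\label{eq:b}
\end{align}
\end{lemma}

\begin{proof}
All constants implied by $O(\cdot)$ in this proof are universal.

\textbf{Step 1}: the case $\alpha=0$. Integrating the gradient along a segment gives
\[
\Phi(x+y)-\Phi(x)=\big\langle\varphi'(t)\,y_j\{1+\tfrac12\ell_{j,t}(y)\}\big\rangle^*+\int_0^1\big\langle\varphi'(t)\,y_jR_{j,t}(sy)\big\rangle^*ds.
\]
The first term is a quadratic polynomial in $y$, so it has the same mean at $X$ and at $Y$. Lemma \ref{rem} then gives $|\bE\Phi(x+X)-\bE\Phi(x+Y)|\lesssim\delta\mI^*$. The same argument with the family $\pi_j$ gives $|\bE\Psi(x+X)-\bE\Psi(x+Y)|\lesssim\delta\mI$.

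\textbf{Step 2}: expansion in $\alpha$. The first two derivatives of $u\mapsto\bE\varphi(u+\zeta)$ are bounded by $1$. Also $y^T\nabla^2\psi\,y=\sum_jw_jy_j^2-(\sum_jw_jy_j)^2\ge0$. Hence $|y^T\nabla^2\Phi\,y|\le\sum_j\pi_jy_j^2$ at every point, and likewise for $\Psi$.

We have $|\ell_j(X)|\le3\delta\le1/2$, so $|\eta_j|\le2|\ell_j(X)|\le6\delta\le1$. On the segment from $x+X$ to $x+X+\alpha\eta$ we therefore have $\pi_j\le e^6\pi_j(x)$. Thus
\[
\bE\Phi(x+X+\alpha\eta)=\bE\Phi(x+X)+\alpha\,\bE[\eta^T\nabla\Phi(x+X)]+O(\alpha^2\mI),
\]
and the same holds for $\Psi$.

\textbf{Step 3}: the linear terms. Since $\langle\ell_j(X)\rangle=0$, Lemma \ref{rem}(i) gives
\[
\eta^T\nabla\Psi(x+X)=\big\langle\{1+\ell_j(X)+R_j(X)\}\log(1+\ell_j(X))\big\rangle=\{\tfrac12+O(\delta)\}\langle\ell_j(X)^2\rangle.
\]
This proves (\ref{eq:a}). Next,
\[
\bE[\eta^T\nabla\Phi(x+X)]=\bE\big\langle\varphi'(t)\,\eta_j\{1+\ell_{j,t}(X)+R_{j,t}(X)\}\big\rangle^*.
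\]
The first of the three terms is $O(\mI)$, because $\bE\ell_j(X)=0$ implies $|\bE\eta_j|\lesssim\bE\ell_j(X)^2$. The second is $O(\sqrt{\mI\,\mI^*})$ by the Cauchy--Schwarz inequality. The third is $O(\mI^*)$ by Lemma \ref{rem}(i). As $\mI\le\mI^*$, this proves (\ref{eq:b}).
\end{proof}

\begin{proposition}\label{core}
Let $r\ge1$ be an integer and $T'\sim N(0,r\Sigma)$. Then
\[
d(S_n+T',T_n+T')\lesssim\delta\Big(L+\sum_{k=r}^{n+r-1}\frac1k\Big).
\]
In particular, $d(S_n,T_n)\lesssim\delta(L+\log n)$.
\end{proposition}

\begin{proof}
Put $\alpha=1/(8C_0)$. By homogeneity we may assume $\delta=\alpha^2$, so that $C_0(\delta+\alpha^2)=\alpha/4$. Fix $a\in\R^p$. For $0\le i\le n$, a subscript $i$ on $\Psi,\Phi,\mI,\mI^*$ means that $U$ has covariance $(r+n-i)\Sigma$. Thus $\bE\Psi_i(x+Y)=\Psi_{i-1}(x)$, and likewise for $\Phi$.

\textbf{Step 1}: two perturbed paths. Define
\[
x_0^\pm=a,\qquad x_i^\pm=x_{i-1}^\pm+X_i\pm\alpha\eta_i^\pm,
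\]
where $\eta_i^\pm$ is the vector of Lemma \ref{step} for the $i$th covariance, the point $x_{i-1}^\pm$ and the summand $X_i$. Then $x_n^\pm=a+S_n\pm\alpha\Lambda^\pm$, where $\Lambda^\pm=\sum_i\eta_i^\pm$.

Each $\exp(\Lambda_j^\pm)$ is a product of positive factors $1+\ell(X_i)$, where the linear form $\ell$ is determined by $X_1,\dots,X_{i-1}$. It therefore has mean one. By Jensen's inequality, $D^\pm=\max\{0,m(\Lambda^\pm)\}$ satisfies
\[
\bE D^\pm\le\log(1+p)\le L.
\]

\textbf{Step 2}: the total information. Let $\mathcal J=\sum_{i=1}^n\bE\,\mI_i(x_{i-1}^+)$. Apply (\ref{eq:a}) conditionally, with $\alpha$ and with $-\alpha$, and sum over $i$. This gives
\begin{equation}\label{eq:gain}
\bE\Psi_n(x_n^+)\ge\Psi_0(a)+\tfrac\alpha4\mathcal J,\qquad\bE\Psi_n(x_n^-)\le\Psi_0(a).
\end{equation}
Put $\Xi=\psi(x_n^++T')-\psi(a+S_n+T')$. Since $\psi(x+y)\le\psi(x)+m(y)$, we have
\[
\Xi\le\alpha D^+,\qquad\psi(a+S_n+T')\le\psi(x_n^-+T')+\alpha D^-.
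\]
Together with (\ref{eq:gain}), these inequalities yield
\[
\tfrac\alpha4\mathcal J-\alpha L\le\bE\,\Xi\le\bE\,\Xi_+\le\alpha L.
\]
Hence $\mathcal J\le8L$ and $\bE|\Xi|=2\bE\,\Xi_+-\bE\,\Xi\le3\alpha L$.

\textbf{Step 3}: conclusion. Sum (\ref{eq:b}) along the path $x^+$ and use Lemma \ref{value}:
\[
|\bE\Phi_n(x_n^+)-\Phi_0(a)|\lesssim\mathcal J+\sum_{k=r}^{n+r-1}\frac1k .
\]
Moreover, $|\bE\Phi_n(x_n^+)-\bE\Phi_n(a+S_n)|\le\bE|\Xi|$. Replacing $\psi+\zeta$ by $m$ costs at most $\log p+\bE|\zeta|\lesssim L$ on each side. Since $\delta$ is a universal constant and $a,\varphi$ are arbitrary, the first claim follows. For the second, take $r=1$ and use $\bE|T'|_\infty\lesssim\delta\sqrt L$.
\end{proof}

\subsection{Removing the logarithm of the sample size}

The harmonic sum in Proposition \ref{core} is bounded when $r=n$. The next lemma shows that it is enough to have a Gaussian component that dominates each single summand.

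\begin{lemma}[Matching three moments]\label{match}
Let $T'\sim N(0,\Gamma)$ with $\Gamma$ positive definite, and suppose that $X^T\Gamma^{-1}X\le h^2$ almost surely. Then
\[
d(S_n+T',T_n+T')\lesssim\delta\{L+\sqrt p\,(h^3+hp)\}.
\]
\end{lemma}

\begin{proof}
Let $\omega_i$ equal $2$ with probability $1/8$ and $0$ otherwise, and let $Y_i$ be copies of $Y$. Then $X_i^*=\omega_iX_i+Y_i/\sqrt2$ has the same moments as $X_i$ up to order three. Proposition \ref{core}, applied to $\omega_iX_i$ with $r=n$, gives $d(\sum_iX_i^*,T_n)\lesssim\delta L$.

It remains to replace the $X_i$ in $S_n+T'$ by the $X_i^*$, one at a time. After $k$ replacements the sum has an independent Gaussian component with covariance $\Gamma_k=\Gamma+k\Sigma/2$. Write $\|y\|_k^2=y^T\Gamma_k^{-1}y$, and convolve $\varphi(m(a+\cdot))$ with $N(0,\Gamma_k)$. Placing one derivative on the function and three on the density shows that the fourth derivative of this convolution in direction $y$ is at most $C|y|_\infty\|y\|_k^3$ in absolute value.

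Both $X_i$ and $X_i^*$ lie in the range of $\Sigma$. On this range, $\|y\|_k^2\le\min\{\|y\|_0^2,\,2Q(y)/k\}$, where $Q(y)=y^T\Sigma^+y$ and $\Sigma^+$ is the pseudoinverse. Comparison with an integral gives
\[
\sum_{k\ge0}\|y\|_k^3\le\|y\|_0^3+6\|y\|_0\,Q(y).
\]
By Taylor's formula, the total replacement error is at most $C\,\bE[B(X)+B(X_1^*)]$, where
\[
B(y)=|y|_\infty\{\|y\|_0^3+\|y\|_0Q(y)\}.
\]
We have $|X|_\infty\le\delta$, $\|X\|_0\le h$ and $\bE Q(X)\le p$. Likewise $\bE|Y|_\infty^2\le p\delta^2$, $\bE\|Y\|_0^2\le h^2$ and $\bE Q(Y)\le p$. The independence of $X_1$ and $Y_1$ and the equivalence of Gaussian moments now bound the error by $C\delta\sqrt p\,(h^3+hp)$.
\end{proof}

To produce such a component, we set aside a few observations that dominate all the others.

\begin{lemma}[An optimal design]\label{design}
Let $\nu$ be a compactly supported law on $\R^p$, and let $0<\theta<1$ and $\kappa>0$. There are laws $\nu_1,\nu_0$ with $\nu=\theta\nu_1+(1-\theta)\nu_0$ such that the mean $\mu_1$ and covariance $\Sigma_1$ of $\nu_1$ satisfy
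\[
Q(x):=(x-\mu_1)^T(\Sigma_1+\kappa I_p)^{-1}(x-\mu_1)\le p\quad\text{for $\nu_0$-almost every }x.
\]
\end{lemma}

\begin{proof}
The laws $\nu_1$ with $\theta\nu_1\le\nu$ form a nonempty weakly compact set. Choose one that maximizes $\log\det(\Sigma_1+\kappa I_p)$; this determines $\nu_0$. Note that $\int Q\,d\nu_1\le p$. Suppose that $\nu_0(Q>p)>0$, and let $\nu'=\nu_0(\cdot\mid Q>p)$. Then $(1-t)\nu_1+t\nu'$ is feasible for small $t>0$. The derivative of the criterion at $t=0$ is $\int Q\,d\nu'-\int Q\,d\nu_1>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Assume $\delta=1$, and put $k=p^4$ and $n_1=2k^2$. If $n\le n_1$, the theorem follows from Proposition \ref{core}. Otherwise apply Lemma \ref{design} to the law of $X$, with $\theta=k/n$ and $\kappa=1/k$. Let $\mu_0$ be the mean of $\nu_0$.

Let $S'$ be a sum of $n_1$ independent draws from $(k/n_1)\nu_1+(1-k/n_1)\nu_0$, and let $S''$ be a sum of $n-n_1$ independent draws from $\nu_0$. Let $T'$ and $T''$ be Gaussian with the means and covariances of $S'$ and $S''$.

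\textbf{Step 1}: separating the two groups. The vector $S_n$ is distributed as a sum of $K$ draws from $\nu_1$ and $n-K$ draws from $\nu_0$, where $K\sim\Bin(n,k/n)$. The same holds for $S'+S''$ with $K'\sim\Bin(n_1,k/n_1)$ in place of $K$. The Bernoulli and Poisson laws of mean $u$ are at $\W$-distance $2(e^{-u}-1+u)\le u^2$. Hence $\W(K,K')\le k^2/n+k^2/n_1\le1$, and so $d(S_n,S'+S'')\le2$.

Since $\bE K=\bE K'$, the two sums have the same mean, and
\[
\Cov(S_n)-\Cov(S'+S'')=(\Var K-\Var K')(\mu_1-\mu_0)(\mu_1-\mu_0)^T .
\]
The scalar factor equals $k^2/n_1-k^2/n$, which lies in $[0,1/2]$. Hence $d(T_n,T'+T'')\le2$.

\textbf{Step 2}: replacing the groups. After centering, all summands are bounded by $2$. Since $\log n_1\lesssim L$, Proposition \ref{core} gives $d(S'+S'',T'+S'')\lesssim L$.

Let $\xi\sim N(0,I_p)$. Then $\Gamma=\Cov(T'+\xi)\succeq k(\Sigma_1+\kappa I_p)$. In the norm defined by $\Gamma^{-1}$, $\nu_0$-almost every $x$ is within $\sqrt{p/k}$ of $\mu_1$, and hence so is $\mu_0$. Lemma \ref{match} therefore applies to the centered summands of $S''$ with $h=2p^{-3/2}$. It gives
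\[
d(S''+T'+\xi,\;T''+T'+\xi)\lesssim L.
\]
Removing $\xi$ costs $2\bE|\xi|_\infty\lesssim\sqrt L$. The triangle inequality completes the proof.
\end{proof}

\section{Auxiliary inequalities for empirical processes}\label{sec:emp}

We use some standard facts about VC type classes. Subclasses and classes of differences are again VC type, and the covering bound extends to every $Q$ with $0<QF^2<\infty$. Each of these operations changes $A$ and $v$ by at most universal factors. Multiplying the class and its envelope by an indicator leaves $A$ and $v$ unchanged.

\begin{lemma}[Known maximal inequalities]\label{maximal}
Let $\mF$ be pointwise measurable and VC type, and let $E_n=\bE\|\bG_n\|_\mF\vee\bE\|G_P\|_\mF$.
\begin{enumerate}
\item[(i)] We have $E_n\lesssim\sqrt V\|F\|_{P,2}$.
\item[(ii)] If $F\le\tau$ and $\sup_fPf^2\le\eps^2\tau^2$ with $0<\eps\le1$, then $E_n\lesssim\tau(\eps\sqrt h+h/\sqrt n)$, where $h=v\log(A/\eps)$.
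\end{enumerate}
\end{lemma}

For $\bG_n$ these are \cite[Theorem 2.14.1]{VW} and \cite[Corollary 5.1]{CCK14}. For $G_P$ they follow from Dudley's inequality \cite[Corollary 2.2.8]{VW}.

In the rest of this section $\mF$ is finite and VC type, and processes are viewed as vectors in $\R^\mF$. For a law $Q$, let $S_n(Q)$ have coordinates $\sum_{i\le n}(f(X_i)-Qf)$, with $X_i$ drawn independently from $Q$. Put $D_n(Q)=d(S_n(Q),\sqrt n\,G_Q)$, so that $D_0(Q)=0$.

\begin{lemma}[A bounded layer]\label{layer}
If $Q(F\le\tau)=1$, then $D_n(Q)\lesssim\tau\{V+v\log(1+n/V)\}$.
\end{lemma}

\begin{proof}
Restrict the functions to $\{F\le\tau\}$. Let $\eps^2=V/(n+V)$ and $h=v\log(A/\eps)$, so that $h=V+\frac v2\log(1+n/V)\ge n\eps^2$. Choose an $\eps\tau$-net for $e_Q$ whose log-cardinality is at most $Ch$, and replace each $f$ by a nearest point of the net. By Lemma \ref{maximal}(ii), applied to differences, this changes $S_n(Q)$ and $\sqrt n\,G_Q$ by at most $C\tau h$ in expected sup-norm. Repeated coordinates can be merged without increasing $d$, because only the largest of their shifts $a_f$ affects the maximum. Theorem \ref{max} bounds the remaining distance by $C\tau h$.
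\end{proof}

\begin{lemma}[Splitting a mixture]\label{split}
Let $Q=\theta Q'+(1-\theta)Q''$ with $0<\theta<1$ and $Q(F\le\tau)=1$. If $K\sim\Bin(n,\theta)$, then
\[
D_n(Q)\le\bE D_K(Q')+\bE D_{n-K}(Q'')+C\tau\sqrt V.
\]
\end{lemma}

\begin{proof}
Let $y=(Q'f-Q''f)_f$, so that $|y|_\infty\le2\tau$. Then
\[
S_n(Q)\stackrel d=S_K(Q')+S_{n-K}(Q'')+(K-n\theta)y.
\]
Conditionally on $K$, replace the first two terms by $\sqrt K\,G_{Q'}$ and $\sqrt{n-K}\,G_{Q''}$. This costs at most the two expectations in the statement.

Next replace $K$ by $n\theta$ under the square roots. We have $\bE|\sqrt K-\sqrt{n\theta}|\le\bE|K-n\theta|/\sqrt{n\theta}\le1$, and similarly for $n-K$. By Lemma \ref{maximal}(i), this step costs at most $C\tau\sqrt V$.

Finally, replace $K-n\theta$ by a centered normal variable with the same variance. By Theorem \ref{max} with $p=1$, this costs at most $C\tau$. The resulting vector has the law of $\sqrt n\,G_Q$.
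\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main}}
Take a minimal $\eps\|F\|_{P,2}$-net of $(\mF,e_P)$. Restricting either supremum to this net changes it by at most $\phi_n(\eps)$ in $L^1$. By Corollary \ref{finite},
\[
\W\Big(Z,\sup_{f\in\mF}G_Pf\Big)\le2\phi_n(\eps)+C\Delta_n(H(\eps)).
\]
The quantile coupling attains the left side and does not depend on $\eps$. \qed

\subsection{Proof of Theorem \ref{vc}}
The countable subclass in (A1) is $e_P$-dense, by dominated convergence. So both suprema are increasing $L^1$ limits of maxima over the same finite subclasses, and we may assume that $\mF$ is finite. For $l\ge0$ set
\[
u_l=(V/n)A^{2^l-1},\qquad\tau_l=F^*(u_l).
\]
Then $\tau_l=0$ for large $l$. Multiply all functions by $1\{F\le\tau_0\}$. By Lemma \ref{maximal}(i) and (\ref{eq:trunc}), this changes each supremum by at most $C\Delta_n(V)$ in $L^1$. The new class has envelope $F'=F1\{F\le\tau_0\}$.

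Let $P_l$ be $P$ conditioned on the layer $\{\tau_{l+1}<F'\le\tau_l\}$, and let $n_l$ be the number of observations in that layer. Null sets are omitted throughout. Apply Lemma \ref{split} successively for $l=0,1,\dots$, each time splitting $P(\cdot\mid F'\le\tau_l)$ into $P_l$ and $P(\cdot\mid F'\le\tau_{l+1})$. This gives
\[
D_n(P)\le\sum_{l\ge0}\big\{\bE D_{n_l}(P_l)+C\tau_l\sqrt V\big\}.
\]
We have $\bE n_l\le nu_{l+1}$. Lemma \ref{layer} and Jensen's inequality therefore give $D_n(P)\lesssim V\sum_l2^l\tau_l$.

By (\ref{eq:trunc}), $V\tau_0\le\sqrt n\,\Delta_n(V)$. For $l\ge1$ we have $\log(u_l/u_{l-1})=2^{l-1}\log A$, so
\[
V2^l\tau_l\le2v\int_{u_{l-1}}^{u_l}F^*(u)\,\frac{du}u .
\]
Hence $D_n(P)/\sqrt n\lesssim\Delta_n^{\rm VC}$, and the quantile coupling proves the first claim. The bounds (\ref{eq:vc}) follow from (\ref{eq:holder}) and the inequality $F^*(u)\le\|F\|_{P,q}u^{-1/q}1\{u<1\}$. \qed

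\subsection{Proof of Theorem \ref{lower}}
Let $F^*$ be the rearrangement associated with the given law. Under Lebesgue measure on $(0,1)$ it has that law, and it will serve as the envelope. Below, $\theta\in(0,1/4]$ is a small universal constant.

(i) Put $H=\log(eN)$. On $(0,1)\times\{-1,1\}^N$ with the uniform law, define
\[
f_j(u,s)=s_jF^*(u)1\{u\le\theta H/n\}.
\]
The variables $G_Pf_j$ are independent, with variance $\sigma^2=\int_0^{\theta H/n}(F^*)^2$. Monotonicity of $F^*$ gives $\sigma\sqrt H\ge\sqrt\theta\,\Delta_n(H)$. For a universal $c_1>0$ we have $\bP(\tZ\ge c_1\sigma\sqrt H)\ge c_1$. On the other hand,
\[
\bE|Z|\le\sqrt n\int_0^{\theta H/n}F^*\le\sigma\sqrt{\theta H}.
\]
For small $\theta$, Markov's inequality gives $\bP(Z\ge c_1\sigma\sqrt H/2)\le c_1/2$. This proves (i).

(ii) A class of $\lfloor A^v\rfloor$ functions is VC type with constants $A$ and $v$. Part (i) therefore yields the lower bound $c\Delta_n(V)$. It suffices to match the integral term with a second class. We may assume that this term is positive, so that $V<n$.

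Let $k=\lfloor v/2\rfloor$ and $t_l=\theta k2^l/n$, and let $D\ge1$ be the largest integer with $t_{D+1}<1$. Take $k$ binary trees of depth $D$. For $1\le l\le D$, identify their $k2^l$ nodes at depth $l$ with disjoint intervals of length $\theta/n$ filling $(t_l,t_{l+1})$. Let $w$ equal $w_l=F^*(t_{l+1})$ on these intervals and zero elsewhere, so that $0\le w\le F^*$. Let $\mF$ consist of the functions $-w1_E$, where $E$ is a union of $k$ root-to-leaf paths, one from each tree.

No two nodes of one tree are shattered, so the sets $E$ have VC dimension at most $k$. Under any probability measure, their $L^1$ covering number at radius $\eps^2$ is then at most $e(k+1)(2e/\eps^2)^k$ \cite{H95}. This is at most $(2e/\eps)^{2k}$. Applying the bound to the measure proportional to $w^2\,dQ$ shows that $\mF$ is VC type with constants $A$ and $v$.

Put $K=kn^{-1/2}\sum_lw_l$. Since $t_2\le V/n$ and $t_{D+2}\ge1$,
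\[
K\ge\frac{v}{4\sqrt n}\int_{V/n}^\infty F^*(u)\,\frac{du}u .
\]
Every $f\in\mF$ is non-positive, with $Pf=-\theta K/\sqrt n$. Hence $Z\le\theta K$ surely.

Represent $G_Pf=B(f)-B(1)Pf$, where $B$ is white noise on $(0,1)$. Descend each tree by always moving to the child on which $B$ is smaller. For the resulting function $\hat f$,
\[
B(\hat f)=\sqrt{\theta/n}\,\sum_{i\le k}\sum_{l\le D}w_l\,\xi_{il},
\]
where each $\xi_{il}$ is distributed as the maximum of two independent standard normal variables. Thus $B(\hat f)$ has mean $\sqrt{\theta/\pi}\,K$ and $L^2$ norm at most $\sqrt\theta K$. By the Cauchy--Schwarz inequality, it exceeds $\sqrt\theta K/4$ with probability at least $(\pi^{-1/2}-1/4)^2>1/11$. Since $|B(1)P\hat f|\le\theta K|B(1)|$, for small $\theta$ we get $\bP(\tZ\ge\sqrt\theta K/8)\ge1/20$. Taking also $\theta\le\sqrt\theta/16$ completes the proof. \qed

\begin{remark}[Small variances are not the cause]
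In both examples, with $N\ge2$ in (i), the difference $\bE\tZ-\bE Z$ already has the order of the lower bound. Adding one common independent random sign to all the functions leaves this difference unchanged. The lower bounds on $\bE|Z-\tZ|$ thus persist, with envelope $F+1$, for classes whose variances are all equal and at least one.
\end{remark}

\subsection{Proof of Proposition \ref{rect}}
Replace each vector $x$ by $(x,-x)$. It then suffices to compare the probabilities of the events $\{m(a+x)\le0\}$, since the other rectangles follow by taking limits.

We first check that $m(a+Y)$ has a density bounded by $g_\Sigma$; anti-concentration bounds of this type appear in \cite{CCK15,CCKK26}. Let $\varphi:\R\to[0,1]$ be smooth and non-decreasing, with bounded derivative. Let $\psi_\beta=\beta^{-1}\psi(\beta\,\cdot)$, and evaluate this function and its gradient at $a+Y$. Gaussian integration by parts and the convexity of $\psi_\beta$ give
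\[
g_\Sigma\ge\bE[\varphi(\psi_\beta)\,Y^T\nabla\psi_\beta]\ge\bE[\varphi'(\psi_\beta)\,\nabla\psi_\beta^T\Sigma\nabla\psi_\beta].
\]
Two coordinates of $a+Y$ tie with positive probability only if they are almost surely equal. Hence $\nabla\psi_\beta^T\Sigma\nabla\psi_\beta\to1$ almost surely as $\beta\to\infty$. It follows that $\bE\varphi'(m(a+Y))\le g_\Sigma$, which is the density bound.

When one of two laws has a density bounded by $g_\Sigma$, their Kolmogorov distance is at most $(2g_\Sigma\W)^{1/2}$. Corollary \ref{finite} and (\ref{eq:holder}) complete the proof. \qed

\end{document}
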